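\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Cons}[Thm]{Construction}
\renewcommand{\qedsymbol}{{\bf q.e.d.}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Fn}{\mathfrak n}
\newcommand{\CS}{\mathcal S}
\newcommand{\CR}{\mathcal R}
\newcommand{\CE}{\mathcal E}
\newcommand{\CV}{\mathcal V}
\newcommand{\CA}{\mathcal A}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
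\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{The motivic origin of Eisenstein classes\\ on Siegel threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove Beilinson's Hodge and Tate conjectures for the higher Chow groups $\CH^r(A^n,q)$ of all powers of the universal Abelian surface, at every level, when $q>0$ is even or $q>2n+3$. The method also gives a Manin--Drinfeld theorem for boundary curves on Siegel threefolds, whose only exceptions are of Saito--Kurokawa type.
\end{abstract}

\noindent{\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 14G35 (11F46, 11F67, 11F75, 14C25, 19E15).}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $U$ be a smooth variety over $\bar\Q$. \emph{Beilinson's Hodge conjecture} \cite{B1}, in the form given to it by Jannsen \cite{J}, predicts that the cycle class map
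\[
\CH^r(U,q)_\Q\longrightarrow \Hom_{\rm MHS}\bigl(\Q(-r),H^{2r-q}(U(\C),\Q)\bigr)
\]
is surjective. \emph{Beilinson's Tate conjecture} predicts that the same cycles span the classes in $H^{2r-q}(U,\Q_\ell(r))$ fixed by an open subgroup of the Galois group. For $q\ge1$, the weight of the classes in question exceeds their degree. They are therefore detected on the boundary of $U$, and the problem is to lift boundary cohomology to algebraic cycles.

For modular curves and their Kuga--Sato varieties, this is achieved by the Manin--Drinfeld theorem and by the \emph{Eisenstein symbol} \cite{B2}. For Shimura varieties of higher dimension, the boundary can be analyzed through the map from the Borel--Serre to the Baily--Borel compactification \cite{BS,Z,W}, and Eisenstein series lift many boundary classes to cohomology classes \cite{H}. Hecke operators often show that these lifts are Hodge classes. They do not show that the lifts come from cycles, because the obstruction lies in a (higher) Chow group on which the Hecke action is not under control.

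We treat the Siegel threefold $M$ of principal level $\Gamma=\Gamma(N)$, $N\ge3$. Denote by $A^n$ the $n$-th fibre power of the universal Abelian surface. Its motive over $M$ is a sum of twists of motives $\CV_{a,b}$, indexed by the dominant weights $a\ge b\ge0$ of $\Sp_4$.

\begin{Main}\label{A}
(a)~If $a>b$, then Beilinson's Hodge and Tate conjectures hold for $M$ with coefficients in $\CV_{a,b}$, for all $r$ and all $q\ge1$.\\
(b)~Let $n\ge0$ and $q\ge1$. If $q$ is even, or if $q>2n+3$, then both conjectures hold for $\CH^r(A^n,q)$, for all $r$.
\end{Main}

The essential classes are Harder's Eisenstein classes in degree three, which are attached to elliptic cusp forms of weight $a+b+4$. Let $\pi$ run through the unitary cuspidal representations of $\GL_2(\mathbb A)$ generated by newforms of this weight. Put
\[
I(\pi):=\Ind_{P(\Af)}^{\Sp_4(\Af)}\bigl(\pi_f\otimes|\det|^{(a-b+1)/2}\bigr)
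\]
(normalized induction from the Siegel parabolic), and let $J(\pi)$ be the product of the local Langlands quotients. The sum $\bigoplus_\pi I(\pi)^\Gamma$ occurs in the boundary cohomology at the cusps of $M$. We call its elements \emph{cuspidal residues}.

\begin{Main}\label{B}
(a)~If $a>b$, or if the central character of $\pi$ is not trivial, then every element of $I(\pi)^\Gamma$ is the residue of a class in $H^3_{\mathcal M}(M,\CV_{a,b}(a+2))\otimes\C$.\\
(b)~In the remaining case, the same holds for every element of the kernel of $I(\pi)^\Gamma\to J(\pi)^\Gamma$.
\end{Main}

In case (b), $J(\pi)$ is a Saito--Kurokawa representation. An exception has to be made for it: if $L(1/2,\pi)\neq0$, then the Eisenstein series has a pole, and not all of $I(\pi)$ lifts even to cohomology (cmp.~\cite{H}).

For $a=b=0$, a cuspidal residue $\varphi$ determines a linear combination $Z(\varphi)$ of the rational curves lying over the cusps in the Igusa compactification $\bar M$.

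\begin{Main}\label{C}
The map $\varphi\mapsto Z(\varphi)\in\CH_1(\bar M)\otimes\C$ factors over $\bigoplus_\pi J(\pi)^\Gamma$, where $\pi$ runs through the representations of weight four with trivial central character.
\end{Main}

We do not obtain the conjectures for all $q$. Two families of classes are left, both in parallel weight $a=b$. The first belongs to the holomorphic Siegel Eisenstein series, and occurs for $q=2a+3$. These classes are not supported on any divisor, so our method cannot reach them. The second occurs for $q=1$, where we do not decide what happens to $J(\pi)$ when $L(1/2,\pi)=0$. This is the subject of a conjecture of Harder \cite{H}, recently connected to tautological classes in \cite{CKPPPS}.

The construction of our cycles is not new: we push Eisenstein symbols forward from products of modular curves. Lemma \cite{L1} did this with two symbols, and studied weights for which the resulting classes \emph{vanish} on the boundary. His classes underlie the Euler system of \cite{LSZ}, and a variant with one symbol is used in \cite{HJS}. Ma \cite{Ma} used the same surfaces to show that boundary components of equal dimension are proportional in the rational Chow group of the Baily--Borel compactification, where the curves of Theorem~\ref{C} are contracted. The polylogarithm gives motivic Eisenstein classes for $b=0$ \cite{F,L2}, which are not attached to cusp forms. What we add is the proof that the cycles with one symbol \emph{exhaust} the cuspidal residues, up to the exception in Theorem~\ref{B}.

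The article is organized as follows. Section~\ref{1} reduces both conjectures to an equality between the rank of the group of motivic classes and a Hodge number. Section~\ref{2} locates the relevant Hodge types on the boundary, and identifies the dual of the space of residues with a space of modular symbols.

In Section~\ref{3}, we pair our cycles with a modular symbol $\Phi$. The result (Theorem~\ref{3C}) is a value of a function $R_\Phi$, obtained by averaging $\Phi$ over the cusps of a boundary curve. Thus $\Phi\mapsto R_\Phi$ is a kind of Radon transform, and we need its kernel.

This is determined in Section~\ref{4}, the centre of the proof. When the product of modular curves is moved by the unipotent radical of a Klingen parabolic, $R_\Phi$ becomes the Fourier transform of a finite measure on $\widehat\Z^2$. The restrictions of that measure to the orbits of $\SL_2(\widehat\Z)$ are given by the Fourier coefficients of the cusp forms underlying $\Phi$. Therefore $R_\Phi$ determines these forms (Theorem~\ref{4A}). The argument does not depend on the ramification of the forms.

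In parallel weight, the Eisenstein symbols are modular units, whose divisors have degree zero. Section~\ref{5} shows that this constraint costs at most the quotients $J(\pi)$. Section~\ref{6} treats cohomological degree four, and concludes the proofs of Theorems~\ref{A} and \ref{C}.

\medskip
{\bf Conventions}: Varieties are defined over $\bar\Q\subset\C$. We fix $V=\Q^4$, with symplectic form $\psi$ and symplectic basis $e_1,e_2,f_1,f_2$, where $\psi(e_i,f_i)=1$. Put
\[
G=\Sp(V),\quad V_i=\langle e_i,f_i\rangle,\quad H_i=\SL(V_i),\quad H=H_1\times H_2 .
\]
Let $l_i=\langle e_i\rangle$ and $L_0=l_1\oplus l_2$. For an isotropic subspace $L$, we write $P_L$ for its stabilizer, $N_L$ for the unipotent radical of $P_L$, and $\Fn_L$ for the Lie algebra of $N_L$. Put $P=P_{L_0}$. Given $a\ge b\ge0$, we set
\[
k:=a-b,\qquad m:=a+b+2 .
\]
For a mixed Hodge structure, $h^{r,r}$ is the dimension of the $(r,r)$-part of ${\rm Gr}^W_{2r}$. Finally, $\ee(x)=\exp(2\pi i x)$, which we also view as a character of $\Af/\widehat\Z=\Q/\Z$.

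\section{Motivic classes}\label{1}

This section formulates the property to be proved (Definition~\ref{1A}), and recalls the supply of cycles (Construction~\ref{1D}).

Let $V_{a,b}\subset V^{\otimes(a+b)}$ be the irreducible representation of $G$ of highest weight $(a,b)$. Identifying $V$ with the first cohomology of the fibres of $A$, we get a variation of Hodge structure of weight $a+b$ on $M(\C)=\Gamma\backslash\mathfrak H_2$. By \cite[Thm.~8.6]{An}, it is the realization of a Chow motive $\CV_{a,b}$ over $M$, and the motive of $A^n$ over $M$ is a direct sum of objects
\begin{equation}\label{dec}
\CV_{a,b}(-t)[-a-b-2t],\qquad a\le n .
\end{equation}
The motivic cohomology $H^i_{\mathcal M}(M,\CV_{a,b}(r))$ is a direct factor of
\[
\CH^r(A^{a+b},q)_\Q,\qquad q=2r-i-a-b .
\]

\begin{Def}\label{1A}
A class in $H^i(M,V_{a,b})$ is \emph{motivic of twist $r$} if it lies in the image of $H^i_{\mathcal M}(M,\CV_{a,b}(r))$. We use the same term for complex linear combinations of such classes. Property $(*)_{i,r}$ holds if the dimension of the space of these classes equals $h^{r,r}(H^i(M,V_{a,b}))$.
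\end{Def}

\begin{Lem}\label{1B}
Property $(*)_{i,r}$ implies Beilinson's Hodge and Tate conjectures for $H^i(M,V_{a,b}(r))$.
\end{Lem}

\begin{proof}
Motivic classes are both Hodge and Tate, so it suffices to bound the dimensions of these two spaces by $h^{r,r}$. Both inject into ${\rm Gr}^W_{2r}$, for reasons of weight. This settles the Hodge case. By the comparison theorem of $\ell$-adic Hodge theory (see \cite{DN} for its compatibility with morphisms of motives), the $\ell$-adic ${\rm Gr}^W_{2r}$ is Hodge--Tate, and the multiplicities of its Hodge--Tate weights are its Hodge numbers. Hence its restriction to an open subgroup contains at most $h^{r,r}$ copies of $\Q_\ell(-r)$.
\end{proof}

Let $Y$ be the connected open modular curve of principal level $N'\ge3$, with group $\Delta\subset\SL_2(\Z)$. Let $j\ge0$ and $\epsilon\in H^1(Y,\Sym^jV_1)$. For $\gamma\in\SL_2(\Z)$, the class $\gamma^*\epsilon$ is represented near $i\infty$ by
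\begin{equation}\label{nf}
\epsilon(\gamma)\,(f_1+xe_1)^j\,dx,\qquad x={\rm Re}\,\tau,
\end{equation}
for a unique number $\epsilon(\gamma)$. The function $\gamma\mapsto\epsilon(\gamma)$ is the \emph{residue} of $\epsilon$. It is left invariant under $\Delta$, right invariant under upper triangular unipotent matrices, and of parity $(-1)^j$.

\begin{Thm}[Manin--Drinfeld, Beilinson \cite{B2,SS}]\label{1C}
Every function with these three properties, and of sum zero over $\Delta\backslash\SL_2(\Z)$ if $j=0$, is the residue of a motivic class of twist $j+1$.
\end{Thm}

These classes will be called \emph{Eisenstein symbols}. They form a complement to the interior cohomology, whose Hodge types are $(j+1,0)$ and $(0,j+1)$.

\begin{Cons}\label{1D}
Let $g\in G(\Q)$, and choose $N'$ such that $g(\Delta\times\Delta)g^{-1}\subset\Gamma$. Then $(\tau_1,\tau_2)\mapsto g\cdot{\rm diag}(\tau_1,\tau_2)$ defines a finite morphism
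\[
\iota_g:Y\times Y\longrightarrow M .
\]
Using $g$, we identify $\iota_g^*V_{a,b}$ with the local system of the restriction of $V_{a,b}$ to $H$. It is a sum of variations $\Sym^{j_1}V_1\boxtimes\Sym^{j_2}V_2(-t)$, with $j_1+j_2+2t=a+b$. This decomposition lifts to Chow motives \cite{An,T}. Hence the Gysin map $\iota_{g*}$ sends a motivic class of degree $i$ and twist $s$ with coefficients in $\Sym^{j_1}V_1\boxtimes\Sym^{j_2}V_2$ to a motivic class of degree $i+2$ and twist $s+t+1$ (cmp.~\cite[Sect.~6]{LSZ}).

Realize $V_{a,b}$ as the Cartan product of $k$ copies of $V$ and $b$ copies of $V_{1,1}\subset\bigwedge^2V$. The vector $\eta:=e_1\wedge f_1-e_2\wedge f_2\in V_{1,1}$ is fixed by $H$. Multiplication by $\eta^b$ thus embeds $\Sym^kV_1\boxtimes\Q(-b)$ into $V_{a,b}$. Define
\[
\CE\subset H^3(M,V_{a,b})\otimes\C
\]
as the span of the classes $\iota_{g*}(\epsilon\boxtimes1)$, for all $g$ and $N'$ and all Eisenstein symbols $\epsilon\in H^1(Y,\Sym^kV_1)$. Its elements are motivic of twist $a+2$.
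\end{Cons}

\section{Boundary cohomology and modular symbols}\label{2}

We first show that in degrees at most three, the classes to be constructed are detected at the cusps (Corollary~\ref{2B}). We then describe the dual of the cohomology at the cusps.

The boundary of the Baily--Borel compactification $M^*$ consists of the \emph{cusps}, indexed by the $\Gamma$-classes of Lagrangians in $V$, and of open modular curves, indexed by the $\Gamma$-classes of lines. Let $\nu$ be the number of these curves. The boundary $\partial$ of the Borel--Serre compactification is the disjoint union of $e_S$, $e_K$ and $e_B$, the unions of the open faces of Siegel, Klingen and Borel type. Under the map to $M^*$, the pre-image of the cusps is $\bar e_S=e_S\cup e_B$, and that of the curves is $e_K$ (\cite{Z}, \cite[Sect.~5 and 6]{W}). By proper base change, the exact sequences
\begin{gather*}
H^i_c(M)\longrightarrow H^i(M)\longrightarrow H^i(\partial),\\
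H^i_c(e_K)\longrightarrow H^i(\partial)\longrightarrow H^i(\bar e_S),
\end{gather*}
with coefficients in $V_{a,b}$, are localization sequences on $M^*$. In particular, they are sequences of mixed Hodge structures.

For a Lagrangian $L$, let $\Gamma_L$ be the image of $\Gamma\cap P_L$ in $\GL(L)$. It is the principal congruence subgroup of level $N$ of $\SL(L\cap\Z^4)$. Kostant's theorem \cite{K} and the description of the degeneration of Hodge structures \cite{BW} give the following (cmp.~\cite{H,L1}).

\begin{Prop}\label{2A}
Define integers by the table
\[
\begin{array}{c|cccc}
j&0&1&2&3\\ \hline
(d_j,s_j)&(k,0)&(m,b+1)&(m,a+2)&(k,a+b+3)\\
(d_j',s_j')&(b,0)&(a+1,0)&(a+1,b+1)&(b,a+2)
\end{array}
\]
(a)~$H^i(\bar e_S)$ has a filtration with graded pieces $\bigoplus_LH^{i-j}(\Gamma_L,H^j(\Fn_L,V_{a,b}))$, the sum running over the cusps. The $j$-th piece is of type $(s_j,s_j)$, and $H^j(\Fn_L,V_{a,b})\cong\Sym^{d_j}L$ under $\SL(L)$.\\
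(b)~$H^i_c(e_K)$ has a filtration whose graded pieces are subquotients of the $\bigoplus_CH^{i-j}_c(C,\Sym^{d_j'}(-s_j'))$, the sum running over the boundary curves. Here $\Sym^d$ is the standard variation of weight $d$ on $C$.
\end{Prop}

\begin{Cor}\label{2B}
Let $i\le3$ and $2r>i+a+b$.\\
(a)~We have $h^{r,r}(H^i_c(e_K))=0$. The map $H^i(M)\to H^i(\bar e_S)$ is injective on $(r,r)$-parts.\\
(b)~We have $h^{r,r}(H^i(M))=0$, unless $i=3$ and either $r=a+2$, or $a=b$ and $r=2a+3$.
\end{Cor}

\begin{proof}
The only diagonal Hodge type in $H^1_c(C,\Sym^d)$ is $(0,0)$. The group $H^2_c(C,\Sym^d)$ vanishes if $d>0$, and is of type $(1,1)$ if $d=0$. So the diagonal types in $H^i_c(e_K)$ are among $(0,0)$, $(1,1)$ for $i=2$, and $(b+1,b+1)$ for $i=3$. None has weight greater than $i+a+b$. The weights of $H^i_c(M)$ are at most $i+a+b$, too. This proves (a). Part (b) follows from Proposition~\ref{2A}~(a), since $\Gamma_L$ is free, and has no invariants in $\Sym^dL$ for $d>0$.
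\end{proof}

From now on, coefficients are extended to $\C$. Put
\[
W_L:=H_1(\Fn_L,V_{a,b}),\quad\text{so that}\quad W_L^\vee=H^1(\Fn_L,V_{a,b}^\vee).
\]
The group $N_L$ acts trivially on $W_L$, and $W_L\cong\Sym^mL$ under $\SL(L)$.

\begin{Def}\label{2C}
(a)~A \emph{symbol} $\Phi$ assigns to each Lagrangian $L$ and each pair of lines $l,l'\subset L$ an element $\Phi_L(l,l')\in W_L^\vee$, subject to
\[
\Phi_L(l,l')+\Phi_L(l',l'')=\Phi_L(l,l'').
\]
The group $G(\Q)$ acts on symbols. Let $\CS_\Gamma$ be the space of those fixed by $\Gamma$.\\
(b)~The subspace $\CS^{bd}_\Gamma$ of \emph{boundary symbols} consists of the symbols $\Phi_L(l,l')=\beta(l',L)-\beta(l,L)$, where $\beta(l,L)\in W_L^\vee$ is a $\Gamma$-invariant family.
\end{Def}

Each $\beta(l,L)$ belongs to the line in $W_L^\vee$ fixed by the unipotent subgroup of $\SL(L)$ attached to $l$. Since $m>0$, the family $\beta$ is determined by $\Phi$. So $\CS_\Gamma^{bd}$ is a sum of lines, one for each $\Gamma$-class of flags $l\subset L$.

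By \cite[Prop.~4.2]{AS}, we have $\CS_\Gamma=\bigoplus_LH^1_c(\Gamma_L,W_L^\vee)$. This is a subspace of $H^2_c(e_S,V_{a,b}^\vee)$, and the whole of it if $a>b$. We shall need representatives. Write the points of $\mathfrak H_2$ as $x+iy$, in tube coordinates adapted to $L$, so that $x,y\in\Fn_L\otimes\mathbb R=\Sym^2L_{\mathbb R}$. The point $y/\sqrt{\det y}$ varies in a hyperbolic plane, whose rational boundary points are the lines of $L$. Choose a closed $\Gamma_L$-invariant one-form on this plane, with values in $W_L^\vee$ and with compact support modulo $\Gamma_L$, whose integral from $l$ to $l'$ is $\Phi_L(l,l')$. Representing $W_L^\vee$ by Kostant's harmonic cocycles in $\Fn_L^\vee\otimes V_{a,b}^\vee$, we get a closed two-form $\omega_L$, invariant under $N_L(\mathbb R)$ and $\Gamma\cap P_L$. The image
\[
\delta\Phi\in H^3_c(M,V_{a,b}^\vee)
\]
of $\Phi$ under $H^2_c(e_S)\to H^2(\partial)\to H^3_c(M)$ is represented by the sum over the cusps of the forms
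\begin{equation}\label{rep}
d\rho(\det y)\wedge\omega_L .
\end{equation}
Here $\rho$ is a smooth function passing from $0$ to $1$ on $[T,2T]$, for any large $T$.

\begin{Def}\label{2D}
The space of \emph{residues} is
\[
\CR_\Gamma:=\CS_\Gamma^\vee=\bigoplus_LH^1\bigl(\Gamma_L,H^2(\Fn_L,V_{a,b})\bigr).
\]
Define $\res:H^3(M,V_{a,b})\to\CR_\Gamma$ by $\res(c)(\Phi)=\langle c,\delta\Phi\rangle$. A residue is \emph{cuspidal} if it annihilates $\CS_\Gamma^{bd}$.
\end{Def}

If $a>b$, then $\res$ is the restriction to $\bar e_S$, by Poincar\'e duality.

\begin{Prop}\label{2E}
Assume $a>b$. The kernel of $\delta$ on $\CS_\Gamma^{bd}$ equals $\CS_\Gamma^{bd}$ if $b>0$. It has codimension at most $\nu$ if $b=0$.
\end{Prop}

\begin{proof}
With coefficients in $V_{a,b}^\vee$, the sequence
\[
H^1(\bar e_K)\longrightarrow H^2_c(e_S)\longrightarrow H^2(\partial)
\]
is exact. Its first arrow is the restriction to $e_B$, followed by the connecting map of the pair $(\bar e_S,e_B)$. Consider the component of $e_B$ indexed by $l\subset L$, and let $\Fn$ be the Lie algebra of the corresponding maximal unipotent subgroup. The first cohomology of this component is $H^1(\Fn,V_{a,b}^\vee)$. By Kostant's theorem, it is a sum of two lines, one for each simple root. The line belonging to the long root equals both
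\[
H^0\bigl(\Fn/\Fn_L,H^1(\Fn_L,V_{a,b}^\vee)\bigr)\quad\text{and}\quad
H^1\bigl(\Fn/\Fn_l,H^0(\Fn_l,V_{a,b}^\vee)\bigr).
\]
By the first description, the connecting map sends the sum of these lines onto $\CS_\Gamma^{bd}$. By the second, this sum is the target of the residue map on $\bigoplus_CH^1(C,\Sym^b)\subset H^1(\bar e_K)$. Now apply Theorem~\ref{1C} to each of the $\nu$ curves $C$.
\end{proof}

\section{Residues of the Gysin images}\label{3}

Our goal here is a formula for the residues of the generators of $\CE$ (Theorem~\ref{3C}).

Let $X\in\Fn_{L_0}$ be the endomorphism sending $f_2$ to $e_2$, and the other basis vectors to zero. It belongs to the Lie algebra of $H_2$, hence annihilates $v_0:=f_1^k\eta^b\in V_{a,b}$. Therefore $X\otimes v_0$ is a one-cycle. Let $w_0\in W_{L_0}$ be its class. The element of the diagonal torus multiplying $e_i$ by $t_i$ multiplies $w_0$ by $t_1^{-k}t_2^2$.

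\begin{Lem}\label{3A}
There is an $\SL(L_0)$-isomorphism $W_{L_0}\cong\Sym^mL_0$ sending $w_0$ to $e_1^be_2^{a+2}$.
\end{Lem}

\begin{proof}
The two vectors have the same weight under the torus of $\SL(L_0)$, so we have to show that $w_0\ne0$. Let $E\in\mathfrak{sl}(L_0)\subset\mathfrak{sp}(V)$ be given by $Ee_1=e_2$, $Ef_2=-f_1$ and $Ee_2=Ef_1=0$. Then $[E,X]=0$, $E\eta=2e_2\wedge f_1$ and $E^2\eta=0$. Hence
\[
E^b(X\otimes v_0)=2^b\,b!\;X\otimes f_1^k(e_2\wedge f_1)^b .
\]
This is a non-zero cycle of weight $(-a,b+2)$. It is not a boundary, because the first coordinate of every weight of $\bigwedge^2\Fn_{L_0}\otimes V_{a,b}$ is at least $1-a$. So $E^bw_0\ne0$.
\end{proof}

\begin{Def}\label{3B}
For $\Phi\in\CS_\Gamma$ and $g\in G(\Q)$, put
\[
u_\Phi(g):=\Phi_{gL_0}(gl_1,gl_2)(gw_0).
\]
This function is left invariant under $\Gamma$. By strong approximation, it extends uniquely to a function on $G(\Af)$ that is left invariant under the closure of $\Gamma$. Define
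\[
R_\Phi(g):=\int_{H_2(\widehat\Z)}u_\Phi(gh)\,dh ,
\]
where $dh$ is the Haar measure of mass one.
\end{Def}

The function $u_\Phi$ is right invariant under $N_{L_0}$, and transforms by $t_1^{-k}t_2^2$ under the rational diagonal torus. Consequently, $R_\Phi$ transforms by $t_1^{-k}$ under the rational upper triangular subgroup of $H_1$. Moreover,
\begin{equation}\label{inv}
R_\Phi\ \text{is right invariant under}\ H_2(\Af).
\end{equation}
Indeed, $t_2^2=|t_2|_f^{-2}$ for rational $t_2$. After averaging on the right over the diagonal torus of $H_2(\widehat\Z)$, the function $h\mapsto u_\Phi(gh)$ is therefore a density on $\mathbb P^1(\Af)$, and $R_\Phi(g)$ is its total mass.

\begin{Thm}\label{3C}
Let $g$ and $N'$ be as in Construction~\ref{1D}. There is a constant $c\ne0$ such that for all $\epsilon\in H^1(Y,\Sym^kV_1)$ and $\Phi\in\CS_\Gamma$,
\[
\bigl\langle\iota_{g*}(\epsilon\boxtimes1),\delta\Phi\bigr\rangle
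=c\sum_{\gamma\in\Delta\backslash H_1(\Z)}\epsilon(\gamma)\,R_\Phi(g\gamma).
\]
\end{Thm}

\begin{proof}
The left hand side is the integral over $Y\times Y$ of $(\epsilon\boxtimes1)\wedge\iota_g^*\delta\Phi$. Represent $\delta\Phi$ by (\ref{rep}), and $\epsilon$ by a form of the shape (\ref{nf}) near each cusp.

As $T$ grows, the support of (\ref{rep}) shrinks to the cusps of $M^*$. The map $\iota_g$ extends continuously from the product of the compactified modular curves to $M^*$, and only pairs of cusps are sent to cusps. For large $T$, the integral is thus a sum of local terms, one for each pair of cusps.

Represent such a pair by $(\gamma_1,\gamma_2)\in H(\Z)$, and translate by the inverse of $g':=g\gamma_1\gamma_2$. The map becomes $(\tau_1,\tau_2)\mapsto{\rm diag}(\tau_1,\tau_2)$, where $\tau_i=x_i+iy_i$, the $x_i$ are taken modulo $N'$, and both $y_i$ are large. The cusp becomes $L_0$. Trivialize the coefficients by $N_{L_0}(\mathbb R)$-invariant sections. Then
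\[
\epsilon\boxtimes1=\epsilon(\gamma_1)\,v_0\,dx_1 .
\]
So only the component of $\omega_{L_0}$ involving $dx_2$ contributes. It is obtained by evaluating Kostant's cocycles on $X$. The local term is therefore, up to a fixed sign, the product of $\epsilon(\gamma_1)$ and three integrals:
\begin{enumerate}
\item[(i)] that of $dx_1\,dx_2$, which gives $(N')^2$;
\item[(ii)] that of $d\rho$ along the variable $y_1y_2$, which gives $1$;
\item[(iii)] that of the one-form underlying $\omega_{L_0}$, evaluated on $X\otimes v_0$, along the variable $y_1/y_2$.
\end{enumerate}
Here we use that $y_1/y_2$ stays in a fixed compact subset of $(0,\infty)$ on the support of $\omega_{L_0}$. For large $T$, the condition that both $y_i$ be large thus imposes no restriction.

The path in (iii) is the geodesic joining $l_1$ and $l_2$. Hence the third integral is $u_\Phi(g')$. Summing over $\gamma_2$ gives a positive multiple of $R_\Phi(g\gamma_1)$, the factor depending only on $N'$.
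\end{proof}

\begin{Rem}
The geodesic arises because $\iota_g$ does not extend to the Borel--Serre compactifications. For $\lambda>0$ and $y\to\infty$, the points $(i\lambda y,iy)$ tend to a point of the corner that is independent of $\lambda$. Their images in $\mathfrak H_2$ tend to pairwise different points of the Siegel face. In particular, the functoriality statement in \cite[Sect.~3]{W} does not hold for this embedding. The other results of \cite{W}, including those used above, do not depend on it.
\end{Rem}

\section{Fourier inversion}\label{4}

We now determine the kernel of $\Phi\mapsto R_\Phi$, and deduce that for $a>b$ the space $\CE$ is as large as it can be (Corollary~\ref{4C}).

\begin{Thm}\label{4A}
Let $a\ge b\ge0$. The kernel of $\Phi\mapsto R_\Phi$ on $\CS_\Gamma$ is contained in $\CS_\Gamma^{bd}$. If $b=0$, then its codimension in $\CS_\Gamma^{bd}$ is at least $\nu$.
\end{Thm}

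The proof will follow Lemma~\ref{4B}. Fix $\Phi\in\CS_\Gamma$. For $x\in\Q$, let $\mu(x)\in\SL(L_0)\subset P$ fix $e_1$ and send $e_2$ to $e_2+xe_1$. For $g\in G(\Z)$, put
\[
U_g(x):=u_\Phi(g\mu(x)).
\]

\begin{Lem}\label{4B}
There are unique $c_n(g)\in\C$ such that
\[
U_g(x)=\sum_{n\in\Z}c_n(g)\,\ee(nx/N)\quad(x\in\Q),\qquad\sum_n|c_n(g)|<\infty .
\]
(a)~If $c_n(g)=0$ for all $n\ne0$ and all $g\in G(\Z)$, then $\Phi\in\CS^{bd}_\Gamma$.\\
(b)~Let $b=0$, and let $\Phi$ be the boundary symbol attached to $\beta$. Then $c_0(g)$ depends only on $\beta(gl_1,gL_0)$, and vanishes if and only if the latter does.
\end{Lem}

\begin{proof}
Uniqueness holds since the series defines a continuous function on $\mathbb R$.

Identify the line $\langle e_2+xe_1\rangle$ with $x\in\mathbb P^1(\Q)$, and $l_1$ with $\infty$. Identify $\Sym^mL_0$ with the polynomials in $z$ of degree at most $m$, by $e_1\mapsto1$ and $e_2\mapsto-z$. By Lemma~\ref{3A},
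\[
U_g(x)=(g^{-1}\Phi)_{L_0}(\infty,x)\bigl((x-z)^{a+2}\bigr).
\]
By the Eichler--Shimura isomorphism, $(g^{-1}\Phi)_{L_0}$ is the sum of three modular symbols: a boundary symbol, the symbol
\[
(l,l')\longmapsto\Bigl(w\mapsto\int_l^{l'}F(z)w(z)\,dz\Bigr)
\]
of a cusp form $F$ of weight $m+2$ and level $N$, and the complex conjugate of the symbol of a second such form $F'$.

Write $F=\sum_{n\ge1}a_n\ee(nz/N)$. Hecke's estimate $\sum_{n\le t}|a_n|^2=O(t^{m+2})$ gives $\sum_{n\le t}|a_n|=O(t^{(m+3)/2})$. Since $b\le a$,
\[
\frac{m+3}2=\frac{a+b+5}2<a+3 .
\]
Hence $\sum|a_n|n^{-a-3}$ converges, and termwise integration yields
\[
\int_\infty^xF(z)(x-z)^{a+2}dz=\kappa\sum_{n\ge1}a_nn^{-a-3}\,\ee(nx/N),
\]
where $\kappa\ne0$ depends only on $a$ and $N$. In the same way, $F'$ provides the terms with $n<0$.

Consider a boundary symbol. The functional attached to $x$ is a multiple of evaluation at $z=x$, and annihilates $(x-z)^{a+2}$. The functional attached to $\infty$ is a multiple of the coefficient of $z^m$. That coefficient of $(x-z)^{a+2}$ is $0$ if $b>0$, and $(-1)^a$ if $b=0$. So a boundary symbol contributes only to $c_0(g)$, in the way claimed in (b). Under the hypothesis of (a), we get $F=F'=0$ at every cusp, as $G(\Z)$ is transitive on Lagrangians.
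\end{proof}

\begin{proof}[Proof of Theorem~\ref{4A}]
Fix $g\in G(\Z)$. The function $U_g$ depends only on $g$ modulo $N$, and is unchanged when $g$ is multiplied on the right by an integral point of $N_{L_0}$. For $h\in H_2(\Z)$, the coefficient $c_n(gh)$ therefore depends only on $he_2$ modulo $N$. It defines a locally constant function $c_n(\xi)$ on the set
\[
\Xi:=H_2(\widehat\Z)e_2
\]
of primitive vectors of $\widehat\Z e_2\oplus\widehat\Z f_2=\widehat\Z^2$. The element $-1$ of $H_2$ fixes $l_1$, $l_2$ and $w_0$, and conjugates $\mu(x)$ to $\mu(-x)$. Hence
\begin{equation}\label{sym}
c_n(-\xi)=c_{-n}(\xi).
\end{equation}

For $v\in V_2$, define $\theta(v)\in G(\Q)$ by
\[
e_1\mapsto e_1,\qquad f_1\mapsto f_1+v,\qquad y\mapsto y+\psi(v,y)e_1\quad(y\in V_2).
\]
It belongs to $\mu(\psi(v,e_2))N_{L_0}$, and $\theta(v)h=h\theta(h^{-1}v)$ for $h\in H_2$. Thus
\[
u_\Phi\bigl(g\theta(v)h\bigr)=U_{gh}\bigl(\psi(v,he_2)\bigr),\qquad h\in H_2(\Z).
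\]
For fixed $v$, both sides factor over a finite congruence quotient of $H_2(\Z)$. Averaging, we obtain
\begin{equation}\label{four}
R_\Phi\bigl(g\theta(v)\bigr)=\sum_{n\in\Z}\int_\Xi c_n(\xi)\,\ee\bigl(\psi(v,n\xi)/N\bigr)\,d\xi ,
\end{equation}
where $d\xi$ is the invariant measure of mass one.

Let $\lambda_n$ be the image of the measure $c_n(\xi)d\xi$ under $\xi\mapsto n\xi$. Only finitely many series $U_{gh}$ occur, so $\lambda:=\sum_n\lambda_n$ converges in total variation, by Lemma~\ref{4B}. Every character of $\widehat\Z^2$ has the form $\ee(\psi(v,\cdot)/N)$. Formula (\ref{four}) thus lists all Fourier coefficients of the finite measure $\lambda$.

Assume now that $R_\Phi=0$. Then $\lambda=0$. By (\ref{sym}), we have $\lambda_{-n}=\lambda_n$. The sets $n\Xi$, $n\ge0$, are pairwise disjoint, because the coordinates of a point of $n\Xi$ generate the ideal $n\widehat\Z$. Hence every $\lambda_n$ vanishes. For $n\neq0$, multiplication by $n$ is injective, and we get $c_n(g)=0$. As $g$ was arbitrary, $\Phi$ is a boundary symbol by Lemma~\ref{4B}~(a). For $n=0$, we get
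\begin{equation}\label{zero}
\int_\Xi c_0(\xi)\,d\xi=0 .
\end{equation}

Let $b=0$. On $\CS_\Gamma^{bd}$, condition (\ref{zero}) involves only the values of $\beta$ on flags whose line is $gl_1$. It is not trivial. Indeed, let $\beta\ne0$ be supported on the $\Gamma$-class of $(gl_1,gL_0)$. Then $c_0(\xi)$ is non-zero exactly if $\xi\equiv\pm e_2$ modulo $N$, and it is an even function by (\ref{sym}). Letting $gl_1$ run through the $\nu$ classes of lines, we obtain $\nu$ independent conditions.
\end{proof}

\begin{Cor}\label{4C}
Assume $a>b$.\\
(a)~We have $\res(\CE)=\res(H^3(M,V_{a,b}))$, and this space contains all cuspidal residues.\\
(b)~Property $(*)_{3,a+2}$ holds.
\end{Cor}

\begin{proof}
Since $k>0$, the residue of an Eisenstein symbol can be prescribed freely. By Theorem~\ref{3C}, the annihilator of $\res(\CE)$ in $\CS_\Gamma$ is therefore the kernel of $\Phi\mapsto R_\Phi$. It contains $\ker\delta$, the annihilator of $\res(H^3(M,V_{a,b}))$. Comparing Theorem~\ref{4A} with Proposition~\ref{2E}, we see that the two annihilators are equal, and contained in $\CS_\Gamma^{bd}$. This proves (a). By Corollary~\ref{2B}~(a),
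\[
h^{a+2,a+2}\bigl(H^3(M,V_{a,b})\bigr)\le\dim\res\bigl(H^3(M,V_{a,b})\bigr)\le\dim\CE ,
\]
whence (b).
\end{proof}

\section{Parallel weight}\label{5}

This section completes the proof of Theorem~\ref{B}. When $a=b$, the annihilator of $\res(\CE)$ may be larger than the kernel of $\Phi\mapsto R_\Phi$. We show that the difference has no generic constituent at any prime.

Let $\CS$ and $\CS^{bd}$ be the unions of the $\CS_\Gamma$ and of the $\CS_\Gamma^{bd}$ over all levels. They are admissible representations of $G(\Af)$, and $\Phi\mapsto R_\Phi$ is equivariant for left translation of functions. By construction, $\CS/\CS^{bd}$ is induced from the interior cohomology of $\GL(L_0)$ with coefficients in $W_{L_0}^\vee$. A scalar $t\in\GL(L_0)$ acts on $W_{L_0}$ by $t^{2-k}$, and the square root of the modulus character of $P$ is $|\det|^{3/2}$. The Eichler--Shimura isomorphism thus identifies the contragredient of $\CS/\CS^{bd}$ with
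\[
\CR^{cusp}=\bigoplus_\pi I(\pi),
\]
in the notation of the introduction. Its $\Gamma$-invariants are the cuspidal residues.

Fix a prime $p$, and let $U\subset G$ be the maximal unipotent subgroup attached to $l_1\subset L_0$. An irreducible representation of $G(\Q_p)$ is called \emph{generic} if it admits a Whittaker functional for some non-degenerate character of $U(\Q_p)$. The next statement goes back to Ginzburg, Rallis and Soudry \cite{GRS}; the proof is short in our case.

\begin{Lem}\label{5A}
The representation $C_c^\infty(G(\Q_p)/H(\Q_p))$ has no generic subquotient.
\end{Lem}

\begin{proof}
Let $\chi$ be a non-degenerate character. Twisted Jacquet functors are exact. By \cite[Thm.~6.9]{BZ}, it thus suffices to show that $\chi$ is non-trivial on the stabilizer in $U(\Q_p)$ of each point. A point is an ordered decomposition $V_{\Q_p}=V'\perp V''$ into symplectic planes.

If $L_0$ meets $V'$ or $V''$, then $L_0=l'\oplus l''$, with $l'\subset V'$ and $l''\subset V''$. One of these lines differs from $l_1$. The transvections along it lie in $N_{L_0}$ and fix the point, and $\chi$ is non-trivial on them.

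Otherwise, $L_0$ is the graph of an anti-isometry from $V'$ to $V''$. Its stabilizer in $\SL(V')\times\SL(V'')$ maps isomorphically to $\SL(L_0)$, and is conjugate under $N_{L_0}(\Q_p)$ to the standard copy of that group. Its intersection with $U$ is therefore conjugate under $U(\Q_p)$ to a simple root subgroup, on which $\chi$ is non-trivial.
\end{proof}

\begin{Prop}[Sally--Tadi\'c]\label{5B}
Let $\pi_p$ be an irreducible tempered representation of $\GL_2(\Q_p)$, and let $I_p$ be the representation of $G(\Q_p)$ induced from $\pi_p\otimes|\det|^{1/2}$. If the central character of $\pi_p$ is not trivial, then all constituents of $I_p$ are generic. If it is trivial, then the same holds for the kernel of the map from $I_p$ to its Langlands quotient.
\end{Prop}

\begin{proof}
The representation $I_p$ is the restriction of the corresponding induced representation of $\GSp_4(\Q_p)$. By \cite{ST} (see \cite[Table~A.1]{RS}, groups I, II, V, VI, X and XI), the latter is irreducible and generic in the first case. In the second, it has length two, with generic subrepresentation. An irreducible representation of $\GSp_4(\Q_p)$ restricts to a direct sum of irreducible representations, which are conjugate under the diagonal torus. They are generic if the original representation is. The restriction of the Langlands quotient is irreducible, since $I_p$ has a unique maximal proper subrepresentation.
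\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
For $a>b$, apply Corollary~\ref{4C}~(a). So let $a=b$.

Let $\CA\subset\CS$ be the subrepresentation of those $\Phi$ for which $R_\Phi$ is right invariant under $H(\Af)$. Suppose that $\Phi\in\CS_\Gamma$ annihilates $\res(\CE)$. By Theorems~\ref{1C} and \ref{3C}, we have $R_\Phi(g\gamma)=R_\Phi(g)$ for all $g\in G(\Q)$ and $\gamma\in H_1(\Z)$. Since $k=0$, the function $R_\Phi$ is also invariant under the rational upper triangular subgroup of $H_1$. It is thus invariant under $H_1(\Q)$, and by density, under $H_1(\Af)$. In view of (\ref{inv}), we get $\Phi\in\CA$. Consequently, \emph{every residue annihilating $\CA^\Gamma$ belongs to $\res(\CE)$.}

The space $R(\CA)$ of functions $R_\Phi$, $\Phi\in\CA$, is admissible. Its contragredient is therefore a quotient of $C_c^\infty(G(\Af)/H(\Af))$. Let $\mathcal Q$ be the contragredient of the image of $\CA$ in $\CS/\CS^{bd}$. It is a quotient of $\CR^{cusp}$. By Theorem~\ref{4A}, it is also contained in the contragredient of $R(\CA)$. By Lemma~\ref{5A}, it has no generic subquotient under any $G(\Q_p)$.

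The local components of each $\pi$ are tempered, by Deligne's theorem, so Proposition~\ref{5B} applies. If the central character of $\pi$ is non-trivial, then it is so at some prime, and $I(\pi)\to\mathcal Q$ is zero. If it is trivial, then $I(\pi)\to\mathcal Q$ factors over the Langlands quotient at every prime, hence over $J(\pi)$. All residues named in Theorem~\ref{B} thus annihilate $\CA^\Gamma$.
\end{proof}

\section{Higher Chow groups and boundary curves}\label{6}

It remains to prove Theorems~\ref{A} and \ref{C}. For the first, only degree four is missing. There we use the generation of the top cohomology by modular symbols, as in \cite{AR,Gu}.

\begin{Prop}\label{6A}
Let $a\ge b\ge0$ and $2r>4+a+b$. Then $(*)_{4,r}$ holds.
\end{Prop}

\begin{proof}
By Poincar\'e duality, $H^4(M,V_{a,b})$ is the second Borel--Moore homology of $M$. The relative homology of the partial Borel--Serre compactification of $\mathfrak H_2$ modulo its boundary is concentrated in degree two, where it is the Steinberg module ${\rm St}$ \cite[Sect.~8]{BS}. Hence
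\[
H^4(M,V_{a,b})=({\rm St}\otimes V_{a,b})_\Gamma .
\]
By the Solomon--Tits theorem, ${\rm St}$ is generated by the classes of apartments. These are represented by the flats $\{g\cdot{\rm diag}(iy_1,iy_2)\}$, $g\in G(\Q)$, each of which factors over $\iota_g$. Therefore the Gysin maps
\[
\iota_{g*}:H^2(Y\times Y,\iota_g^*V_{a,b})(-1)\longrightarrow H^4(M,V_{a,b})
\]
are jointly surjective. Their sources are sums of structures
\[
H^1(Y,\Sym^{j_1})\otimes H^1(Y,\Sym^{j_2})(-t-1),\qquad j_1+j_2+2t=a+b .
\]
Decompose each factor into interior cohomology and Eisenstein symbols. The product of the interior parts has weight $4+a+b$. The mixed products have no diagonal Hodge type. So the $(r,r)$-part is spanned by products of two Eisenstein symbols, whose Gysin images are motivic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $q=2r-i-a-b\ge1$. The cohomological dimension of $\Gamma$ is four \cite{BS}. By Corollary~\ref{2B}~(b), Corollary~\ref{4C}~(b) and Proposition~\ref{6A}, property $(*)_{i,r}$ holds unless $a=b$, $i=3$ and $r\in\{a+2,2a+3\}$. In these cases, $q=1$ or $q=2a+3$. Lemma~\ref{1B} now gives (a). Part (b) follows from (\ref{dec}), whose twists and shifts preserve $q$.
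\end{proof}

For the rest of the section, $a=b=0$. The Igusa compactification $\bar M$ is smooth, and its boundary $D$ has simple normal crossings \cite{I}. The components $D_i$ are elliptic modular surfaces of level $N$. The pre-image $D^0$ of the cusps of $M^*$ is the union of their singular fibres, and contains all double curves of $D$. The space $\partial$ is homotopy equivalent to a deleted neighbourhood of $D$. This gives a morphism of mixed Hodge structures
\[
\alpha:H^3(\partial)\longrightarrow H^4_D(\bar M)=H_2(D)(-3).
\]

\begin{Cons}\label{6B}
A cuspidal residue $\varphi\in H^3(\bar e_S)$ lifts to a class $\tilde\varphi\in H^3_c(e_S)$. The image of $\tilde\varphi$ in $H^4_c(M)=H_2(M)$ is carried by an arbitrarily small neighbourhood of $D^0$. Retracting onto $D^0$, we get an element $Z(\varphi)\in H_2(D^0,\C)$, that is, a linear combination of the components of $D^0$. Its class in $H_2(D)$ is $\alpha(\tilde\varphi)$.
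\end{Cons}

The kernel of $\alpha$ comes from $H^3(D)$, and has weights at most three. Since $\varphi$ has weight four, $Z(\varphi)$ is non-zero on $D$ whenever $\varphi\ne0$. The relations of Theorem~\ref{C} thus do not hold within the boundary.

Call a one-cycle on $D$ \emph{special} if it is a linear combination of components of $D^0$ and of torsion multisections of the $D_i$.

\begin{Lem}\label{6C}
A special cycle whose class lies in the image of $H^3_c(e_K)$ under $\alpha$ vanishes in $\CH_1(D)\otimes\C$.
\end{Lem}

\begin{proof}
We have $h^{2,2}(H^3_c(e_K))=0$ by Corollary~\ref{2B}~(a). So the cycle is homologically trivial on $D$. The kernel of $\bigoplus_iH_2(D_i)\to H_2(D)$ is spanned by the differences of the two copies of each double curve. We may therefore assume that the cycle lies on one $D_i$, and is homologically trivial there.

Over an open modular curve, the difference of a torsion section and the zero section is torsion in the Picard group of the universal curve, because the Hodge bundle is torsion. Passing to a finite cover of the base and pushing forward, we see that a torsion multisection is rationally equivalent, up to torsion, to a multiple of the zero section plus a cycle on $D^0$. For a homologically trivial combination, the zero section does not occur, and the rest is a combination of degree zero of full fibres over cusps. It vanishes by the Manin--Drinfeld theorem.
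\end{proof}

In particular, the class of $Z(\varphi)$ in $\CH_1(D)\otimes\C$ does not depend on the lift $\tilde\varphi$.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\varphi$ belong to the kernel of the map to $\bigoplus_\pi J(\pi)^\Gamma$. By the proof of Theorem~\ref{B}, we have $\varphi=\res(c)$ for some $c\in\CE$. The class $c$ is of type $(2,2)$, so it has no component in the $H^0(\Gamma_L,H^3(\Fn_L))$. Its restriction to $\bar e_S$ therefore equals $\varphi$, and $c_{|\partial}-\tilde\varphi$ comes from $H^3_c(e_K)$.

By construction, $c$ is the class of an element of $\CH^2(M,1)\otimes\C$ given by modular units on the surfaces $\iota_g(Y\times Y)$. Let $Z'$ be the sum of the divisors of these units on the closures of the surfaces in $\bar M$, with the corresponding coefficients. It is rationally trivial on $\bar M$. It is supported on $D$, where its class is $\alpha(c_{|\partial})$, for the appropriate choice of sign.

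The cycle $Z'$ is special. Indeed, let $\tau$ be the coordinate on a boundary curve, and $z$ the coordinate on the elliptic curve over it. Each branch of $\iota_g(Y\times Y)$ approaching that boundary curve has an equation $z=s\tau+s'$, with $s,s'\in\Q$.

Lemma~\ref{6C} now applies to $Z'-Z(\varphi)$. Hence $Z(\varphi)=Z'=0$ in $\CH_1(\bar M)\otimes\C$.
\end{proof}

\end{document}
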